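\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Go}{\mathring{G}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title[Universality of the Tracy--Widom to Gumbel transition]{Universality of the Tracy--Widom to Gumbel transition for non-Hermitian random matrices}
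\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the matrices $\sqrt{(1+\tau)/2}\,W_1+\ii\sqrt{(1-\tau)/2}\,W_2$, where $W_1$ and $W_2$ are independent complex Wigner matrices of size $n$ and $\tau\in[0,1)$ depends on $n$. For Gaussian entries, Bender showed that the rightmost eigenvalues pass from Poisson to Airy statistics when $1-\tau$ is of order $n^{-1/3}$, and he conjectured that this transition is universal. We prove that his limit theorem holds unchanged, in every regime of $\tau$, whenever the entry distribution satisfies $s^4\PP[|X|>s]\to0$. This condition is also shown to be necessary in every regime. The proof uses neither Hermitization nor a local law.
\end{abstract}

\maketitle

\section{Introduction of the model}

\subsection{Introduction}
The largest eigenvalue of the Gaussian unitary ensemble (GUE) fluctuates according to the Tracy--Widom law $F_{TW}$, \cite{TW}. The same was proved for Wigner matrices under various hypotheses in \cite{Sos}, \cite{TV} and \cite{EYY}, and Lee and Yin \cite{LY} found the exact extent of this universality. By a \emph{Wigner matrix} we mean a Hermitian $n\times n$ matrix with independent entries on and above the diagonal. Those above the diagonal are distributed as $X/\sqrt n$, where $\E X=\E X^2=0$ and $\E|X|^2=1$, and those on it as $X'/\sqrt n$, where $X'$ is real and centered with finite variance. The theorem of Lee and Yin says that the Tracy--Widom law holds if and only if
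\begin{equation}\label{tail}
\lim_{s\to\infty}s^4\,\PP[|X|>s]=0.
\end{equation}

For the Ginibre ensemble of matrices with iid complex Gaussian entries, the relevant extreme value law is the Gumbel law $F_G(t)=e^{-e^{-t}}$. It describes both the spectral radius, \cite{Rider}, and the largest real part of the eigenvalues, \cite{Bender}. Here universality came much later. For iid entries with finite moments of all orders, the local statistics near a point of the unit circle were treated in \cite{CES} and the location of the rightmost eigenvalue in \cite{CESX}. Gumbel and Poisson limits for the extremal eigenvalues were then obtained by Cipolloni, Erd\H{o}s and Xu \cite{CEX}, using Girko's Hermitization, multi-resolvent local laws and Dyson Brownian motion.

\subsection{The elliptic Wigner ensemble}
The Hermitian and the iid models are joined by the family
\begin{equation}\label{model}
A=\sqrt{\frac{1+\tau}{2}}\,W_1+\ii\sqrt{\frac{1-\tau}{2}}\,W_2,\qquad \tau=\tau_n\in[0,1),
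\end{equation}
with $W_1$ and $W_2$ Hermitian. When these are independent GUE matrices, Bender \cite{Bender} proved that the right edge of the spectrum is governed by the limit $\sigma\in[0,\infty]$ of
\[
\sigma_n=n^{1/6}\sqrt{1-\tau_n}.
\]
The rescaled eigenvalues converge to a Poisson process if $\sigma=\infty$, to the Airy process with independent Gaussian imaginary parts if $\sigma=0$, and to an interpolating determinantal process otherwise. He conjectured that the transition, and its scale, are universal for models whose spectrum collapses to a one-dimensional set.

The interpolating process has since been found in a Gaussian chiral ensemble, \cite{AB}, and its last particle distribution has been expressed through an integro-differential Painlev\'e equation, \cite{BL}. Akemann and Phillips \cite{AP} computed its real and quaternionic analogues, and listed universality as an open problem. For non-Gaussian entries there is a local elliptic law at fixed $\tau$, \cite{AK}, and Osman \cite{Osman} proved bulk universality for smooth entry distributions when $1-\tau$ is of order $n^{-1}$. To our knowledge, the fluctuations of the rightmost eigenvalue were known to be universal only for the two end models, in \cite{LY} and \cite{CEX}.

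In this paper we prove the conjecture for the family (\ref{model}), over the whole range of $\tau$. For $\nu=(i,j)$ with $i\le j$, write
\[
w_\nu=w_{ij}=(W_1(i,j),W_2(i,j)),
\]
regarded as a vector in $\R^4$ if $i<j$ and in $\R^2$ if $i=j$. Then $A=A(w)$ is a real-linear function of $w=(w_\nu)$. We call $A(w)$ an \emph{elliptic Wigner matrix} if the following conditions hold.
\begin{itemize}
\item[(W1)] The vectors $w_\nu$ are independent and centered, and $w_{ij}$ has covariance matrix $(2n)^{-1}I_4$ for $i<j$.
\item[(W2)] As $s\to\infty$,
\[
\sup_{n,\,i<j}s^4\,\PP[\sqrt n|w_{ij}|>s]\to0\quad\text{and}\quad
\sup_{n,\,i}s^2\,\PP[\sqrt n|w_{ii}|>s]\to0 .
\]
\end{itemize}
The entries need not be identically distributed or have densities, and $W_1$ need not be independent of $W_2$. Two independent Wigner matrices obeying (\ref{tail}) give an example. We reserve the letter $g$ for the vector $w$ of two independent GUE matrices.

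Theorem \ref{main} states that all of Bender's limits hold for every elliptic Wigner matrix. Theorem \ref{necessity} shows that, for two independent copies of a Wigner matrix, the limit law of the rightmost eigenvalue fails in every regime if (\ref{tail}) is violated.

The proof rests on the fact that the number of eigenvalues inside a contour is locally constant as long as no eigenvalue lies on the contour. We multiply a function of such numbers by a smooth cutoff, which vanishes unless certain $\ell^4$ norms of the resolvent $(z-A)^{-1}$ are moderate along the whole contour. The product is a smooth function of the entries. Its derivatives obey deterministic bounds which are strong enough for a comparison with only two matching moments. Since the cutoff can only decrease a non-negative function, we need to know that it is usually equal to one only for Gaussian matrices and sparse perturbations of them. This is deduced from the Schur decomposition and Mehler's formula.

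Several ingredients have precedents. Comparison under a smooth cutoff to good configurations is used in \cite{TV}, and a cutoff on the least singular value in \cite{CEX}. That two moments suffice at a Hermitian edge was found in \cite{EYY}. Resolvent bounds are transferred from the Gaussian case in \cite{KY}, and smoothed maxima are compared in \cite{LLM}. We use the cumulant expansion of \cite{KKP}, and we split off the large entries as in \cite{LY}. The recursion for the resolvent in the Schur basis is the one used for eigenvector overlaps in \cite{CM} and \cite{BD}.

Bender's conjecture also refers to random normal matrices. Those models, and real matrices, are not treated here.

\section{Formulation of results}

\subsection{Preliminaries on the Gaussian ensemble}
Point processes on $\R^2$ are regarded as random locally finite counting measures, with the vague topology. For $0\le\sigma<\infty$, let $Z_\sigma$ be Bender's interpolating process. It is determinantal, and its kernel can be written (see \cite{BL})
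\[
M_\sigma\big((\xi_1,\eta_1),(\xi_2,\eta_2)\big)=\frac1{\sqrt\pi}\int_0^\infty\phi_\sigma(\xi_1+s,\eta_1)\overline{\phi_\sigma(\xi_2+s,\eta_2)}\,\ud s,
\]
where
\[
\phi_\sigma(\xi,\eta)=\exp\Big\{-\frac{\eta^2}{2}+\frac{\sigma^2}{2}(\xi+\ii\sigma\eta)+\frac{\sigma^6}{12}\Big\}\operatorname{Ai}\Big(\xi+\ii\sigma\eta+\frac{\sigma^4}{4}\Big).
\]
In particular, $Z_0$ is the Airy point process with independent $N(0,1/2)$ second coordinates. Let $Z_\infty$ be the Poisson process with intensity $\pi^{-1/2}e^{-\xi-\eta^2}$. For every $\sigma\in[0,\infty]$ the intensity of $Z_\sigma$ is integrable over each half-plane $\{\xi>t\}$, and
\[
F_\sigma(t)=\PP\big[Z_\sigma\text{ has no point in }(t,\infty)\times\R\big]
\]
is a continuous distribution function, with $F_0=F_{TW}$ and $F_\infty=F_G$; see \cite{Bender}.

Suppose that $\sigma_n\to\sigma\in[0,\infty]$. If $\sigma=\infty$, put $\hat\tau_n=(1+\tau_n)/2$ and
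\begin{equation}\label{scale1}
\begin{gathered}
a_n=\hat\tau_n^{1/2}\frac{\sigma_nn^{-2/3}}{\sqrt{6\log\sigma_n}},\qquad
b_n=\hat\tau_n^{-1/4}\frac{\sigma_n^{5/2}n^{-2/3}}{(6\log\sigma_n)^{1/4}},\\
c_n=1+\tau_n+a_n\Big(3\log\sigma_n-\frac54\log(6\log\sigma_n)-\log(2\pi\hat\tau_n^{3/4})\Big).
\end{gathered}
\end{equation}
If $\sigma<\infty$, put
\begin{equation}\label{scale2}
a_n=n^{-2/3},\qquad b_n=\sigma_nn^{-2/3},\qquad c_n=1+\tau_n.
\end{equation}
Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $A(w)$, repeated according to algebraic multiplicity, and define
\[
Z_n^w=\{(\xi_j,\eta_j)\}_{j=1}^n=\Big\{\Big(\frac{\re\lambda_j-c_n}{a_n},\frac{\im\lambda_j}{b_n}\Big)\Big\}_{j=1}^n,
\qquad F_n^w(t)=\PP\big[\max_j\xi_j\le t\big].
\]

\begin{theorem}[Bender {\cite{Bender}}]\label{bender}
If $\tau_n\in[0,1)$ and $\sigma_n\to\sigma\in[0,\infty]$, then $Z_n^g$ converges weakly to $Z_\sigma$, and $F_n^g(t)\to F_\sigma(t)$ for every $t$.
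\end{theorem}

\subsection{The tail condition}
When (\ref{tail}) fails, a single entry can push an eigenvalue far to the right, whatever the degree of non-Hermiticity.

\begin{theorem}\label{necessity}
Let $W_1$ and $W_2$ be independent copies of a Wigner matrix which does not satisfy (\ref{tail}). Then, for every sequence $\tau_n\in[0,1)$,
\[
\limsup_{n\to\infty}\PP\big[\max_j\re\lambda_j>3\big]>0.
\]
\end{theorem}
This is proved in Section \ref{necessityproof}.

\subsection{Universal edge scaling limits}
The main result is that there is no other obstruction.

\begin{theorem}\label{main}
Let $A(w)$ be an elliptic Wigner matrix with parameter $\tau_n\in[0,1)$.
\begin{itemize}
\item[(i)] If $\sigma_n\to\infty$, then with the scaling (\ref{scale1}), $Z_n^w$ converges weakly to the Poisson process $Z_\infty$, and $F_n^w(t)\to F_G(t)$ for every $t$.
\item[(ii)] If $\sigma_n\to\sigma\in[0,\infty)$, then with the scaling (\ref{scale2}), $Z_n^w$ converges weakly to $Z_\sigma$, and $F_n^w(t)\to F_\sigma(t)$ for every $t$.
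\end{itemize}
\end{theorem}

\begin{corollary}\label{criterion}
Let $W_1$ and $W_2$ be independent copies of a Wigner matrix. The following are equivalent.
\begin{itemize}
\item[(a)] Condition (\ref{tail}) holds.
\item[(b)] As $n\to\infty$,
\[
\sup_{0\le\tau<1}\ \sup_{x\in\R}\Big|\PP\big[\max_j\re\lambda_j(A(w))\le x\big]-\PP\big[\max_j\re\lambda_j(A(g))\le x\big]\Big|\to0.
\]
\item[(c)] $F_n^w\to F_\sigma$ pointwise for at least one sequence $\tau_n$ with $\sigma_n\to\sigma\in[0,\infty]$.
\end{itemize}
\end{corollary}

\begin{proof}
Assume (a). Every subsequence of any sequence $\tau_n$ has a further subsequence on which $\sigma_n$ converges. Along it, $F_n^w$ and $F_n^g$ converge to the same continuous distribution function, and hence uniformly. This gives (b). Theorem \ref{bender} shows that (b) implies (c). Finally, $c_n+a_nt\le2+o(1)$ for each $t$, so (c) implies $\PP[\max_j\re\lambda_j>3]\to0$, and (a) follows from Theorem \ref{necessity}.
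\end{proof}

\begin{remark}
Let $B$ have iid entries distributed as $X/\sqrt n$, with $X$ as in the introduction and satisfying (\ref{tail}). Taking $W_1=(B+B^*)/\sqrt2$ and $W_2=(B-B^*)/(\ii\sqrt2)$ exhibits $B$ as an elliptic Wigner matrix with $\tau=0$. So the Gumbel law for its rightmost eigenvalue holds under (\ref{tail}), and in particular under a finite fourth moment. We do not claim that (\ref{tail}) is necessary in this example, where $W_1$ and $W_2$ are dependent.
\end{remark}

\begin{remark}
In part (ii), $\sigma_n$ may tend to zero arbitrarily fast. The imaginary parts are still resolved on their own scale $b_n$, which is then far below the eigenvalue spacing.
\end{remark}

\section{Proof of Theorem \ref{necessity}}\label{necessityproof}

We use the following consequence of \cite[Corollary 3.12 and Remark 3.13]{BvH}. Suppose a Hermitian $n\times n$ matrix has zero diagonal and independent centered entries above it, of variance at most $1/n$ and modulus at most $\beta$. Then its norm is at most $C(1+\beta\sqrt{\log n})$ with probability $1-o(1)$, where $C$ is an absolute constant. (The cited bound concerns real symmetric matrices. Apply it to the symmetric dilations of the real and imaginary parts of the upper triangle.)

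\begin{proof}[Proof of Theorem \ref{necessity}]
Let $p(s)=\PP[|X|>s]$. There are $c_0>0$ and $t_k\to\infty$ with $t_k^4p(t_k)\ge c_0$. Choose $s_k\in(0,t_k]$ at which $s^5p(s)$ is at least half of its supremum over $(0,t_k]$. Then $s_k^5p(s_k)\ge c_0t_k/2$, and so
\[
s_k\to\infty,\qquad s_k^4p(s_k)\ge c_0/2,\qquad p(us_k)\le2u^{-5}p(s_k)\quad(0<u\le1).
\]
Fix a small $\vartheta>0$, and put $n=n_k=\lfloor\vartheta p(s_k)^{-1/2}\rfloor$ and $L=s_k/\sqrt n$. Then $n\to\infty$ and $L^4\ge c_0/(2\vartheta^2)$. An off-diagonal entry $W(i,j)$ of either matrix satisfies
\begin{equation}\label{entrytail}
\begin{gathered}
\PP[|W(i,j)|>L]=(1+o(1))\vartheta^2n^{-2},\\
\PP[|W(i,j)|>uL]\le2u^{-5}\vartheta^2n^{-2}\qquad(0<u\le1).
\end{gathered}
\end{equation}
Consider the event that exactly one of the $n(n-1)$ entries above the diagonals exceeds $L/10$ in modulus, and that this entry belongs to $W_1$ and has modulus $L'>L$. By (\ref{entrytail}) and independence, its probability is bounded away from zero. On this event, let $P$ be the Hermitian matrix consisting of that entry and its conjugate. The eigenvalues of $P$ are $\pm L'$ and $0$.

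Put $u=n^{-1/20}$. By (\ref{entrytail}), the probability that some row of $W_1$ or $W_2$ has two off-diagonal entries larger than $uL$ is $O(n^3n^{-7/2})$. If there is no such row, the off-diagonal entries with modulus in $(uL,L/10]$ form matrices of norm at most $L/10$.

The off-diagonal entries truncated at $uL$ have means $O(n^{-1/2-7/8})$, by the Cauchy--Schwarz inequality. Hence they form matrices of norm at most $C+o(L)$ with probability $1-o(1)$. The largest diagonal entry tends to zero in probability, since $X'$ has finite variance.

If $\vartheta$ is small enough, it follows that $L>6$ and that, with probability bounded away from zero, $\|W_1-P\|\le L/8$ and $\|W_2\|\le L/8$. With $\alpha=\sqrt{(1+\tau_n)/2}\ge1/\sqrt2$ we then have
\[
\|A-\alpha P\|\le\sqrt2L/8\le\alpha L'/4 .
\]
Since $P$ is Hermitian, the spectrum of $\alpha P+t(A-\alpha P)$, $0\le t\le1$, stays in the three disjoint discs of radius $\alpha L'/4$ about $0$ and $\pm\alpha L'$. By continuity in $t$, the matrix $A$ has an eigenvalue with real part at least $3\alpha L'/4>3$.
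\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainproof}

Section \ref{seccomparison} states a comparison inequality for eigenvalue counts. The Gaussian resolvent is estimated in Section \ref{secgauss}, the cutoff is constructed in Section \ref{seccutoff}, and the large entries are dealt with in Section \ref{seclarge}. The inequality is then proved in Section \ref{secinterpolation}, and the theorem is deduced in Section \ref{secconclusion}.

Throughout, $\sigma_n\to\sigma\in[0,\infty]$, $\tau=\tau_n$, and $n$ is large. Positive constants $C$ and $c$ do not depend on $n$ and may change from line to line. We write $X_n=O_{\PP}(x_n)$ if $X_n/x_n$ is bounded in probability.

\subsection{The comparison inequality}\label{seccomparison}
Fix $\xi_*\in\R$, $\delta\in(0,1)$ and an integer $k_0\ge1$. For each $n$, let $R_1,\dots,R_{k_0}$ be rectangles contained in
\[
\{z:\ \re z\ge c_n+a_n\xi_*,\ |z|\le2n\}.
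\]
Let $\Gamma$ be the union of their boundaries and the complex conjugates of these boundaries, and let $N_l(w)$ be the number of eigenvalues of $A(w)$ in $R_l$. If $\sigma=0$ and all the rectangles are symmetric about the real axis and lie within distance $Cn^{-2/3}$ of $c_n$, put
\[
S_l(w)=b_n^{-1}\sum_{\lambda_j\in R_l}\im\lambda_j .
\]
Otherwise put $S_l=0$. Write $N=(N_l)$ and $S=(S_l)$, and let $\Omega_\delta$ be the event that all eigenvalues of $A(g)$ are at distance at least $\delta a_n$ from $\Gamma$.

\begin{proposition}\label{comparison}
Let $f:\mathbb Z^{k_0}\times\R^{k_0}\to[0,1]$ be smooth in the second variable, with derivatives up to order five bounded on $\mathbb Z^{k_0}\times\R^{k_0}$. Under (W1) and (W2),
\[
\E f(N(w),S(w))\ge\E\big[f(N(g),S(g))1_{\Omega_\delta}\big]-o(1).
\]
\end{proposition}

To control $S$ when $\sigma_n$ is very small we need a difference quotient of resolvents. Put $\theta=\sigma_n$ if $\sigma=0$ and $\theta=1$ otherwise, and let
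\[
\cA(w)=\begin{pmatrix}A&\theta^{-1}(A-A^*)\\0&A^*\end{pmatrix},\qquad
\cG(z)=(z-\cA)^{-1}=\begin{pmatrix}G^{11}&G^{12}\\0&G^{22}\end{pmatrix}.
\]
Thus
\begin{equation}\label{blocks}
G^{11}(z)=(z-A)^{-1},\qquad G^{22}(z)=G^{11}(\bar z)^*,\qquad G^{12}=\theta^{-1}(G^{11}-G^{22}).
\end{equation}
Since $\sqrt{1-\tau}\le\theta$, the coefficients of the linear map $w\mapsto\cA(w)$ are bounded uniformly in $n$. In the case where $S_l$ is not defined to be zero, the residue theorem gives
\begin{equation}\label{Sformula}
S_l=-\frac{n^{2/3}}{4\pi}\oint_{\partial R_l}(z-c_n)\Tr G^{12}(z)\,\ud z,
\end{equation}
provided no eigenvalue lies on $\Gamma$.

For an $n\times n$ matrix $G$ and $u,v\in\R^n$, write
\[
\langle G\rangle=n^{-1}\Tr G,\qquad\Go=G-\langle G\rangle I,\qquad G_{uv}=u^TGv.
\]
An index $k$ in place of a vector stands for the standard basis vector $\mathbf e_k$. An indexed family $\cV$ of vectors in $\R^n$ is \emph{admissible} if it consists of $\mathbf e_1,\dots,\mathbf e_n$ and at most $128n$ further vectors, all of whose coordinates are bounded by $n^{-1/2}$ in modulus.

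\subsection{Estimates on the Gaussian resolvent}\label{secgauss}
In this section $A=A(g)$, with eigenvalues $\lambda_j=x_j+\ii y_j$. They form a determinantal process with a positive semidefinite kernel, whose intensity at $z=x+\ii y$ is (see \cite{FKS}, \cite{Bender})
\[
\rho(z)=\frac{n}{\pi\sqrt{1-\tau^2}}\exp\Big\{-\frac{nx^2}{1+\tau}-\frac{ny^2}{1-\tau}\Big\}\sum_{k=0}^{n-1}\frac{\tau^k}{2^kk!}\Big|H_k\Big(z\sqrt{\frac n{2\tau}}\Big)\Big|^2.
\]
Here $H_k$ are the Hermite polynomials, and the case $\tau=0$ is understood as a limit. Put
\begin{gather*}
x_*=1+\tau,\qquad \ell=\sqrt{(1-\tau^2)/n},\qquad d=\ell+n^{-2/3},\\
s(x)=d+(x_*-x)_+,\qquad E(x)=e^{-(x-x_*)_+/d}.
\end{gather*}
Note that $\sigma_nn^{-2/3}\le\ell\le\sqrt2\sigma_nn^{-2/3}$.

\begin{lemma}\label{density}
Uniformly in $\tau\in[0,1)$,
\begin{equation}\label{rho1}
\rho(x+\ii y)\le\frac{\min\{1,e^4E(x)\}}{\pi\ell^2},\qquad
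\int_\R\rho(x+\ii y)\,\ud y\le Cn\,s(x)^{1/2}E(x).
\end{equation}
If $\sigma_n\le1$, then also
\begin{equation}\label{rho2}
\int_\R y^2\rho(x+\ii y)\,\ud y\le C\sigma_n^2n^{1/3}s(x)^{3/2}E(x).
\end{equation}
\end{lemma}

\begin{proof}
By continuity we may assume $\tau>0$. Let $0\le u\le1/2$ and $r=1-u$. Multiply the $k$th term of $\rho$ by $r^{k-n}\ge1$ and extend the sum to all $k\geq 0$. Mehler's formula
\[
\sum_{k\ge0}\frac{t^k}{2^kk!}|H_k(\zeta)|^2=\frac1{\sqrt{1-t^2}}\exp\Big\{\frac{2t(\re\zeta)^2}{1+t}+\frac{2t(\im\zeta)^2}{1-t}\Big\},
\]
with $t=r\tau$, gives
\begin{equation}\label{mehler}
\rho(x+\ii y)\le\frac{n}{\pi\sqrt{(1-\tau^2)(1-r^2\tau^2)}}\exp\Big\{n\phi(x)-\frac{nuy^2}{(1-\tau)(1-r\tau)}\Big\},
\end{equation}
where
\[
\phi(x)=-\log(1-u)-\frac{ux^2}{x_*(x_*-u\tau)}.
\]
The choice $u=0$ gives $\rho\le1/(\pi\ell^2)$. Now take $u=1/(ns(x))\le1/(nd)$. Then
\[
n\phi(x_*)\le n\Big(u+\frac{u^2}2+u^3-u-\frac{u^2\tau}{x_*}\Big)\le nu^2(1-\tau)+nu^3\le2 .
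\]
Since $x_*^2-x^2\le2x_*(x_*-x)$, we also have $\phi(x)-\phi(x_*)\le2u(x_*-x)/(1+r\tau)$. Hence $e^{n\phi(x)}\le e^4E(x)$.

The Gaussian factor in (\ref{mehler}) is $e^{-y^2/v}$ with $v=(1-\tau)(1-r\tau)s(x)$, and (\ref{rho1}) follows. If $\sigma_n\le1$, then
\[
v\le(1-\tau)^2s(x)+(1-\tau)/n\le2\sigma_n^2n^{-2/3}s(x),
\]
which gives (\ref{rho2}).
\end{proof}

Write $s_j=s(x_j)$. Integrating in $x$ gives
\begin{equation}\label{sums}
\E\sum_js_j^{-1}\le Cn,\qquad\E\sum_js_j^{-2}\le Cn^{4/3},\qquad\E\#\{j:x_j>x_*\}\le Cnd^{3/2},
\end{equation}
where in the first sum the terms with $s_j>1$ are bounded by $1$. If $\sigma_n\le1$, then also
\begin{equation}\label{ysum}
\E\sum_jy_j^2s_j^{-3}\le C\sigma_n^2n^{2/3}.
\end{equation}

\begin{lemma}\label{gaussresolvent}
Let $D$ be the random set of points $z$ with $\re z\ge c_n+a_n\xi_*$ which are at distance at least $\delta a_n$ from every $\lambda_j$ and every $\bar\lambda_j$. Let $G$ be any block of $\cG$.
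\begin{itemize}
\item[(a)] $\sup_{z\in D}|\langle G(z)\rangle|=O_\PP(1)$.
\item[(b)] Let $\epsilon>0$, let $\Gamma'$ be a deterministic set of at most $n^5$ points, and let $\cV$ be a deterministic admissible family. With probability $1-o(1)$, uniformly in $\Gamma'$ and $\cV$,
\[
|\Go_{uv}(z)|\le n^{-1/4+\epsilon}\qquad\text{for all }z\in\Gamma'\cap D\text{ and }u,v\in\cV.
\]
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The trace.} Suppose first that $\sigma<\infty$. Then $d\le Ca_n$, and so
\begin{equation}\label{separation}
|z-\lambda_j|\ge cs_j,\qquad|z-\bar\lambda_j|\ge cs_j\qquad(z\in D).
\end{equation}
Thus (\ref{sums}) gives (a) for the diagonal blocks.

If $\sigma=\infty$, then $d\le2\ell$ and $a_n=\ell/\sqrt{12\log\sigma_n}$. Moreover,
\begin{equation}\label{omega}
c_n+a_n\xi_*=x_*+\omega_n\ell,\qquad\text{where }\omega_n\to\infty\text{ and }\ell/a_n\le C\omega_n.
\end{equation}
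Now (\ref{separation}) holds whenever $x_j\le x_*$. By (\ref{sums}), the other eigenvalues contribute $O_\PP(d^{3/2}/a_n)$ to $\sup_D|\langle G\rangle|$, and $d^{3/2}/a_n\to0$. So (a) holds for the diagonal blocks in this case too.

If $\theta=1$, (a) follows for $G^{12}$ from (\ref{blocks}). If $\sigma=0$, then by (\ref{sums}), (\ref{ysum}) and (\ref{separation}),
\[
\sup_D|\Tr G^{12}|\le\frac C{\sigma_n}\sum_j\frac{|y_j|}{s_j^2}
\le\frac C{\sigma_n}\Big(\sum_j\frac{y_j^2}{s_j^3}\Big)^{1/2}\Big(\sum_j\frac1{s_j}\Big)^{1/2}=O_\PP(n^{5/6}).
\]
This proves (a).

\emph{Reduction to the Schur basis.} The density of $A$ is proportional to
\[
\exp\{-\ell^{-2}(\Tr AA^*-\tau\re\Tr A^2)\},
\]
and the Jacobian of the Schur decomposition depends only on the eigenvalues, \cite[Chapter 6]{HKPV}. We may therefore write $A=U(\Lambda+T)U^*$ with $U$, $\Lambda$ and $T$ independent. Here $U$ is Haar unitary, $\Lambda=\operatorname{diag}(\lambda_j)$, and $T$ is strictly upper triangular with iid centered complex Gaussian entries of variance $\ell^2$.

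We may enlarge $\Gamma'$ so that it is closed under conjugation. By Lemma \ref{haar}, Markov's inequality and a union bound, (b) will follow once we show that, with probability $1-o(1)$,
\begin{equation}\label{HSgoal}
\|G(z)\|_\HS^2\le n^{3/2+\epsilon}\qquad\text{for all }z\in\Gamma'\cap D.
\end{equation}

For $z\in D$, write $(z-\Lambda-T)^{-1}=(z-\Lambda)^{-1}+P(z)$, where $P(z)$ is strictly upper triangular. For any $z$, put
\[
\psi(\lambda)=\frac{\ell^2}{\max\{|z-\lambda|,\delta a_n\}^2},\qquad\psi_j=\psi(\lambda_j),\qquad\Psi=\sum_j\psi_j.
\]
For $z\in D$ we then have $\|G^{11}(z)\|_\HS^2=\ell^{-2}\Psi+\|P(z)\|_\HS^2$.

The $k$th column $v$ of $(z-\Lambda-T)^{-1}$ has $v_j=0$ for $j>k$, $v_k=(z-\lambda_k)^{-1}$, and
\[
v_j=(z-\lambda_j)^{-1}\sum_{l>j}T_{jl}v_l\qquad(j<k).
\]
Given $\Lambda$, the $j$th row of $T$ is independent of $(v_l)_{l>j}$. Hence $\sum_{l\ge j}|v_l|^2=(1+\psi_j\mathcal E_j)\sum_{l>j}|v_l|^2$, where the $\mathcal E_j$ are independent standard exponential variables. The squared norm of the $k$th column of $P(z)$ is thus distributed as
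\[
\ell^{-2}\psi_k\Big(\prod_{j<k}(1+\psi_j\mathcal E_j)-1\Big)\le\ell^{-2}\psi_k\Big(\sum_{j=1}^n\psi_j\mathcal E_j\Big)\prod_{j=1}^n(1+\psi_j\mathcal E_j).
\]
The $L^{2q}$ norm of $\mathcal E_j$ is at most $2q$. The inequalities of Minkowski and Cauchy--Schwarz therefore give, for each integer $q\ge1$ and $z\in D$,
\begin{equation}\label{Pmoment}
\E\big[\|P(z)\|_\HS^{2q}\,\big|\,\Lambda\big]^{1/q}\le2q\,\ell^{-2}\Psi^2\,\Pi,
\end{equation}
where
\[
\Pi=\prod_j\E\big[(1+\psi_j\mathcal E_j)^{2q}\,\big|\,\Lambda\big]^{1/(2q)}\le e^{2q\Psi}.
\]

\emph{The case $\sigma<\infty$.} By (\ref{sums}) and (\ref{separation}), $\sup_D\ell^{-2}\Psi=O_\PP(n^{4/3})$, so that $\sup_D\Psi=O_\PP(\sigma_n^2)$. The right hand side of (\ref{Pmoment}) is thus $O_\PP(\sigma_n^2n^{4/3})$ uniformly on $D$. Taking $q$ large and applying Markov's inequality conditionally on $\Lambda$, we find that with probability $1-o(1)$,
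\[
\|P(z)\|_\HS^2\le\sigma_n^2n^{4/3+\epsilon}\qquad(z\in\Gamma'\cap D).
\]
This gives (\ref{HSgoal}) for the diagonal blocks, and for $G^{12}$ if $\theta=1$. If $\sigma=0$, then
\[
\sigma_n^2\|G^{12}(z)\|_\HS^2\le C\sum_jy_j^2s_j^{-4}+\|P(z)\|_\HS^2+\|P(\bar z)\|_\HS^2.
\]
The sum is $O_\PP(\sigma_n^2n^{4/3})$ by (\ref{ysum}), since $s_j\ge n^{-2/3}$. So (\ref{HSgoal}) holds again.

\emph{The case $\sigma=\infty$.} Fix $z$ with $\re z\ge x_*+\omega_n\ell$. We claim that, uniformly in $z$,
\begin{equation}\label{psiintegrals}
\int\psi\rho\le\log(1+\sigma_n^3)+C,\qquad\int\psi^k\rho\le C_k\quad(k\ge2).
\end{equation}
By (\ref{rho1}) and (\ref{omega}), the disc $|\lambda-z|<\ell$ contributes at most $C_k\omega_n^{2k}e^{-\omega_n/2}$ to $\int\psi^k\rho$, and this is bounded for each $k\geq1$. For $k\ge2$ the complement of the disc contributes at most $1$, because $\rho\le1/(\pi\ell^2)$.

For $k=1$, write $\lambda=x+\ii y$, put $r_0=(1-\tau)^2$, and divide the complement of the disc into three parts. Where $x>x_*$ we use $\psi\le\min\{1,\ell^2(y-\im z)^{-2}\}$, and (\ref{rho1}) gives a contribution of at most $Cd/\ell\le C$. The strip $x_*-r_0\le x\le x_*$ contributes at most
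\[
\frac1\pi\int_0^{r_0}\int_\R\frac{\ud y\,\ud t}{(t+\ell)^2+y^2}=\log(1+r_0/\ell)\le\log(1+\sigma_n^3).
\]
By the second bound in (\ref{rho1}), the region $x<x_*-r_0$ contributes at most
\[
Cn\ell^2\int_{r_0}^\infty t^{-3/2}\,\ud t\le C.
\]
This proves (\ref{psiintegrals}).

We have $\E(1+t\mathcal E_1)^{2q}=1+2qt+\sum_{k=2}^{2q}\binom{2q}{k}k!\,t^k$. Hence Lemma \ref{hadamard} and (\ref{psiintegrals}) give
\[
\E\Pi^{2q}\le C\sigma_n^{6q},\qquad\E\Psi^{4q}\le C(\log n)^{4q}.
\]
Together with (\ref{Pmoment}), this shows that
\[
\E\big[1_{\{z\in D\}}\|G^{11}(z)\|_\HS^{2q}\big]^{1/q}\le C\ell^{-2}\sigma_n^3(\log n)^2\le Cn^{3/2}(\log n)^2,
\]
where we used $\ell^{-2}\sigma_n^3\le\sigma_nn^{4/3}$ and $\sigma_n\le n^{1/6}$. Since $\theta=1$, Markov's inequality with $q$ large and (\ref{blocks}) give (\ref{HSgoal}) for every block.
\end{proof}

\subsection{Estimates on the cutoff}\label{seccutoff}
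This section is deterministic. Fix an admissible family $\cV$. To an $n\times n$ matrix $G$ we associate the quantities
\begin{equation}\label{quartics}
|\langle G\rangle|^4,\qquad\sum_{k=1}^n|\Go_{kk}|^4,\qquad\sum_{u\in\cV}|\Go_{uv}|^4,\qquad\sum_{u\in\cV}|\Go_{vu}|^4\qquad(v\in\cV),
\end{equation}
and we let $\|G\|_\cV$ be the fourth root of the largest of them. This is a norm, and
\begin{equation}\label{norms}
\tfrac12\max_{u,v\in\cV}|G_{uv}|\le\|G\|_\cV\le Cn^{1/4}\max_{u,v\in\cV}|G_{uv}|.
\end{equation}

Let $\epsilon\in(0,1/10)$ be a constant to be chosen, and put $K=n^\epsilon$ and $p=\lceil6/\epsilon\rceil$. We write $x\lesssim y$ if $|x|\le CK^{C_0}y$, where $C_0$ is an \emph{absolute} constant. The constant $C$ may depend on $\epsilon$, but not on $\cV$ or on the point $w$.

Let $\Gamma'\subset\Gamma$ be an $n^{-3}$-net with $O(n^4)$ points. Let $(q_\beta(w))_\beta$ be the list of all the quantities (\ref{quartics}) for all blocks of $\cG(z)$ and all $z\in\Gamma'$. This list has at most $n^6$ members. Choose a smooth $\chi:\R\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and define
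\[
Q(w)=\sum_\beta\big(K^{-4}q_\beta(w)\big)^p,\qquad\Phi(w)=\chi(Q(w))\,f(N(w),S(w)).
\]
If an eigenvalue of $\cA(w)$ lies in $\Gamma'$, we put $Q=\infty$ and $\Phi=0$. By the choice of $p$,
\begin{equation}\label{Qsmall}
Q\le1\quad\text{if }\|G(z)\|_\cV\le K^{1/2}\text{ for every block $G$ and every }z\in\Gamma'.
\end{equation}

Conversely, suppose $Q\le2$. On $\Gamma'$ we then have $\|G(z)\|_\cV\le2K$, and hence $\|\cG(z)\|\le CnK$. Moving $z$ by at most $n^{-3}$ changes $\cG(z)$ by at most $CK^2/n$ in operator norm. So $\Gamma$ contains no eigenvalue, and by (\ref{norms}),
\begin{equation}\label{apriori}
\|G(z)\|_\cV\le3K\qquad\text{for every block $G$ and every }z\in\Gamma.
\end{equation}
The bound on $\|\cG\|$ also shows that $\{Q\le2\}$ is closed. In a neighbourhood of this set, $N$ is locally constant and $Q$ and $S$ are smooth. Off this set $\Phi$ vanishes. Thus $\Phi$ is a smooth function on the whole space.

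Below, $\partial_{ij}^k$ denotes a partial derivative of order $k$ in the coordinates of $w_{ij}$. The same coordinates are used in all terms of a sum over $i$ and $j$.

\begin{lemma}\label{derivatives}
The following bounds hold at every point $w$.
\begin{itemize}
\item[(a)] $|\partial_{ij}^k\Phi|\lesssim1$ for $i\le j$ and $k\le5$.
\item[(b)] $\sum_{i<j}|\partial_{ij}^k\Phi|\lesssim n^{2-1/6}$ for $1\le k\le4$, and $\sum_i|\partial_{ii}^k\Phi|\lesssim n^{1-1/6}$ for $k=1,2$.
\item[(c)] Let $\kappa$ be a real strictly upper triangular matrix with entries in $[-1,1]$. If the rows and the columns of $n^{-1/2}\kappa$ form subfamilies of $\cV$, then
\[
\sum_{i<j}\kappa_{ij}\partial_{ij}^3\Phi\lesssim n^{3/2-1/12}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $Q(w)\le2$. In this proof $G$ denotes a block of $\cG(z)$ for some $z\in\Gamma$, or its entrywise conjugate. The choice may change from one factor to the next, but never depends on a summation index.

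By (\ref{apriori}), $G_{uv}\lesssim1$ for $u,v\in\cV$, and each of the sequences $(G_{uk})_k$, $(G_{ku})_k$ and $(\Go_{kk})_k$ has $\ell^4$ norm $\lesssim1$. For any $r\le4$ such sequences, H\"older's inequality gives
\begin{equation}\label{holder}
\sum_{k=1}^n|\mathsf a^{(1)}_k\cdots\mathsf a^{(r)}_k|\lesssim n^{1-r/4}.
\end{equation}
Since $\partial\cG=\cG(\partial\cA)\cG$, the derivative $\partial_{ij}^kG_{uv}$ is a linear combination of $O(1)$ monomials
\begin{equation}\label{monomial}
G_{ui_1}G_{j_1i_2}\cdots G_{j_{k-1}i_k}G_{j_kv},\qquad(i_t,j_t)\in\{(i,j),(j,i)\}.
\end{equation}
The coefficients are bounded, and are the same for all $u$, $v$ and all $i<j$.

\emph{Proof of (a).} For a function $\Theta$ of several real variables, let $|D^r\Theta|$ be the sum of the moduli of all its partial derivatives of order $r$. Near $w$ we have $\Phi=\Theta_1((q_\beta),(S_l))$, where $\Theta_1$ is given by the definition of $\Phi$ with $N$ held constant. For $r\le5$, H\"older's inequality gives
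\[
\sum_\beta(K^{-4}q_\beta)^{p-r}\le Q^{1-r/p}n^{6r/p}\le2K^r,
\]
and so $|D^r\Theta_1|\lesssim1$. It remains to bound the derivatives of $q_\beta$ and $S_l$.

By (\ref{monomial}), for $k\geq1$ the matrix $\partial_{ij}^kG$ is a sum of $O(1)$ rank one matrices $B=(G\mathbf e_a)(\mathbf e_b^TG)$, with coefficients $\lesssim1$. By (\ref{holder}), $\langle B\rangle\lesssim n^{-1/2}$. Admissibility gives $\sum_{u\in\cV}|u_a|^4\le C$, so $(G_{ua})_{u\in\cV}$ and $(G_{bu})_{u\in\cV}$ have $\ell^4$ norms $\lesssim1$. It follows that $\|B\|_\cV\lesssim1$, and hence $\|\partial_{ij}^kG\|_\cV\lesssim1$. Leibniz' rule and H\"older's inequality now give $\partial_{ij}^kq_\beta\lesssim1$. Also, (\ref{Sformula}) gives
\begin{equation}\label{Sderivative}
\partial_{ij}^kS_l\lesssim n^{1/3}n^{-1/2}=n^{-1/6}\qquad(1\le k\le5).
\end{equation}
Part (a) follows from the chain rule.

\emph{Elementary variables.} Let $(Y_\alpha)$ be the list of the variables
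\[
n^{1/4}\re G_{uv}(z),\qquad n^{1/4}\im G_{uv}(z)\qquad(u,v\in\cV,\ z\in\Gamma'),
\]
for all blocks, together with the $S_l$. Each $q_\beta$ is a sum of $O(n)$ terms $|\mathsf l|^4$, where $\mathsf l$ is a linear form in $(Y_\alpha)$ whose coefficients have total modulus $O(n^{-1/4})$. As a function of $(Y_\alpha)$ it therefore satisfies
\[
|D^rq_\beta|\le Cn^{-r/4}\sum|\mathsf l|^{4-r}\le Cq_\beta^{1-r/4}\lesssim1\qquad(r\le4).
\]
Hence $\Phi=\Theta_2((Y_\alpha))$ near $w$, with $|D^r\Theta_2|\lesssim1$ for $r\le4$. In the chain rule, the derivatives of $\Theta_2$ do not depend on $(i,j)$. It is therefore enough to prove (b) and (c) with $\partial_{ij}^k\Phi$ replaced by an arbitrary product
\begin{equation}\label{product}
\partial_{ij}^{k_1}Y_{\alpha_1}\cdots\partial_{ij}^{k_r}Y_{\alpha_r},\qquad k_t\ge1,\quad k_1+\dots+k_r=k.
\end{equation}

We use two properties of a variable $Y=Y_\alpha$. First,
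\begin{equation}\label{mass}
\begin{gathered}
Y\text{ is an integral of quantities }G_{uv},\ u,v\in\cV,\text{ against a complex}\\
\text{measure which is independent of $w$ and has total variation }O(n^{1/3}).
\end{gathered}
\end{equation}
For $S_l$ this is (\ref{Sformula}), and for the other variables it is clear. Second,
\begin{equation}\label{first}
n^{-2}\sum_{i<j}|\partial_{ij}Y|^4\lesssim n^{-1}.
\end{equation}
For the real and imaginary parts of $n^{1/4}G_{uv}$ this follows from $\sum_{i,j}|G_{ui}G_{jv}|^4\lesssim1$. For $S_l$, let $\Delta=\partial_{ij}A$. Then $\partial_{ij}\Tr G^{11}=-\frac{\ud}{\ud z}\Tr(\Delta G^{11})$, and similarly for $G^{22}$ with $\Delta^*$. An integration by parts in (\ref{Sformula}) gives
\[
\partial_{ij}S_l=-\frac{n^{2/3}}{4\pi}\oint_{\partial R_l}\Tr\big(\Delta G^{12}+\theta^{-1}(\Delta-\Delta^*)G^{22}\big)\,\ud z.
\]
This is an integral of entries $G_{ij}$ and $G_{ji}$ with total weight $O(1)$. Since $\sum_{i,j}|G_{ij}|^4\lesssim n$, (\ref{first}) follows.

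\emph{Proof of (b).} By (\ref{holder}) and (\ref{monomial}), for $1\le k\le4$,
\[
\sum_{i<j}|\partial_{ij}^kG_{uv}|^2\lesssim n,\qquad\sum_i|\partial_{ii}^kG_{uv}|^2\lesssim1.
\]
Here only the first and last factors of each monomial are summed, the others being $\lesssim1$. By (\ref{mass}) and Minkowski's inequality,
\begin{equation}\label{second}
n^{-2}\sum_{i<j}|\partial_{ij}^kY|^2\lesssim n^{-1/3},\qquad n^{-1}\sum_i|\partial_{ii}^kY|^2\lesssim n^{-1/3}.
\end{equation}
Apply H\"older's inequality to the average of the modulus of (\ref{product}) over $i<j$. Use (\ref{first}) for the factors with $k_t=1$ and (\ref{second}) for the others. The reciprocals of the exponents add up to at most $k/4\le1$, and each factor has norm $\lesssim n^{-1/6}$. On the diagonal there are at most two factors, and (\ref{second}) suffices.

\emph{Proof of (c).} For a product of three first derivatives, (\ref{first}) bounds the sum by $n^{5/4}$. For the other two kinds of products we show that, for $u,v,u',v'\in\cV$,
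\begin{equation}\label{third}
\sum_{i,j}\kappa_{ij}\,\partial_{ij}G_{uv}\,\partial_{ij}^2G_{u'v'}\lesssim n^{3/4},\qquad
\sum_{i,j}\kappa_{ij}\,\partial_{ij}^3G_{uv}\lesssim n.
\end{equation}
By (\ref{mass}) these give the bounds $n^{2/3+3/4}=n^{17/12}$ and $n^{4/3}$, which prove (c).

Let $\mathsf a,\mathsf b,\mathsf a',\mathsf b'$ denote sequences of the form $(G_{uk})_k$ or $(G_{ku})_k$ with $u\in\cV$, and let $r_i\in\cV$ be the $i$th row of $n^{-1/2}\kappa$. For every $i$,
\begin{equation}\label{key}
\sum_j\kappa_{ij}\mathsf b_j\lesssim\sqrt n,\qquad\sum_j\kappa_{ij}G_{jj}\mathsf b_j\lesssim\sqrt n.
\end{equation}
Indeed, the first sum is $\sqrt nG_{ur_i}$ or $\sqrt nG_{r_iu}$. For the second, write $G_{jj}=\langle G\rangle+\Go_{jj}$ and use the first bound and (\ref{holder}). The same bounds hold for $\kappa^T$, so we need only list monomials up to the exchange of $i$ and $j$.

The first sum in (\ref{third}) involves the monomials $\mathsf a_i\mathsf b_j\,\mathsf a'_iG_{ji}\mathsf b'_j$ and $\mathsf a_i\mathsf b_j\,\mathsf a'_iG_{jj}\mathsf b'_i$. By (\ref{holder}) and (\ref{key}), their contributions are bounded by
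\[
\sum_i|\mathsf a_i\mathsf a_i'|\sum_j|\mathsf b_j\mathsf b'_jG_{ji}|\lesssim n^{3/4}
\quad\text{and}\quad
\sum_i|\mathsf a_i\mathsf a'_i\mathsf b'_i|\,\Big|\sum_j\kappa_{ij}G_{jj}\mathsf b_j\Big|\lesssim n^{3/4}.
\]

The second sum involves the monomials
\[
G_{ui}G_{ji}G_{ji}G_{jv},\quad G_{ui}G_{ji}G_{jj}G_{iv},\quad G_{ui}G_{jj}G_{ij}G_{iv},\quad G_{ui}G_{jj}G_{ii}G_{jv}.
\]
The first contributes $\lesssim n^{3/4}n^{1/4}$, by (\ref{holder}) applied in $j$ and then in $i$. The next two contribute $\lesssim\sqrt n\sum_i|G_{ui}G_{iv}|\lesssim n$, by (\ref{key}).

In the last monomial write $G_{ii}=\langle G\rangle+\Go_{ii}$. By (\ref{key}), the part with $\Go_{ii}$ is $\lesssim\sqrt n\sum_i|G_{ui}\Go_{ii}|\lesssim n$. In the other part, split $G_{jj}$ in the same way. Summing first over $i$ shows that the term with $\Go_{jj}$ is also $\lesssim n$. Up to factors $\langle G\rangle$, what remains is
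\[
\sum_{i,j}\kappa_{ij}G_{ui}G_{jv}=\langle G\rangle\sum_jv_j\sum_i\kappa_{ij}G_{ui}+\sqrt n\sum_iG_{ui}\Go_{r_iv}.
\]
The first term is $\lesssim n$ by (\ref{key}), since $\sum_j|v_j|\le\sqrt n$. The second is $\lesssim n$ by H\"older's inequality, since $\sum_i|\Go_{r_iv}|^4\lesssim1$. This proves (\ref{third}).
\end{proof}

\subsection{Estimates on the large entries}\label{seclarge}
By (W2), for all $t>0$,
\begin{equation}\label{weak}
\PP[|w_{ij}|>t]\le Cn^{-2}t^{-4}\quad(i<j),\qquad\PP[|w_{ii}|>t]\le Cn^{-1}t^{-2}.
\end{equation}
For fixed $t$, the constant $C$ can be replaced by $o(1)$. Hence there are positive numbers $\alpha_n\to0$ such that
\begin{equation}\label{maxentry}
\PP\big[\max_\nu|w_\nu|>\alpha_n\big]\to0.
\end{equation}
Put $\gamma=1/100$. We call a vector $h=(h_\nu)$ with support $J$ \emph{sparse} if no two pairs in $J$ have an index in common, and
\[
|J|\le n^{5\gamma},\qquad\max_\nu|h_\nu|\le\alpha_n,\qquad\sum_\nu|h_\nu|^4\le(\log n)^2.
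\]
The vector of large entries,
\begin{equation}\label{defh}
h_\nu=w_\nu1_{\{|w_\nu|>n^{-\gamma}\}},
\end{equation}
is sparse with probability $1-o(1)$. This follows from (\ref{maxentry}) and Markov's inequality. Indeed, by (\ref{weak}), $\E|J|\le Cn^{4\gamma}$ and $\E\sum_\nu|w_\nu|^41_{\{|w_\nu|\le1\}}\le C\log n$, while two pairs in $J$ share an index with probability $O(n^{-1+8\gamma})$.

\begin{lemma}\label{sparse}
If $\epsilon$ is smaller than an absolute constant, then uniformly over deterministic sparse $h$ and admissible $\cV$,
\[
\E\Phi(g+h)\ge\E\big[f(N(g),S(g))1_{\Omega_\delta}\big]-o(1).
\]
\end{lemma}

\begin{proof}
Put $L_n=\min\{\alpha_n^{-1/4},\log n\}$ and $\Upsilon=n^{-1/4}K^{1/4}$. On $\Omega_\delta$ we have $\Gamma\subset D$. By Lemma \ref{gaussresolvent}, after removing from $\Omega_\delta$ an event of probability $o(1)$, every block of the resolvent $\cG$ of $\cA(g)$ satisfies
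\[
|\langle G(z)\rangle|\le L_n,\qquad|\Go_{uv}(z)|\le\Upsilon\qquad(z\in\Gamma',\ u,v\in\cV).
\]
We show that then $Q(g+th)\le1$ for all $t\in[0,1]$.

Fix $t$ and $z\in\Gamma'$. Let $\mathcal I$ be the set of indices occurring in $J$, so that $|\mathcal I|\Upsilon\to0$. The blocks of $\cB=t\cA(h)$ are supported on $\mathcal I\times\mathcal I$. Let $\cG_{\mathcal I}$ be obtained from $\cG$ by replacing the entries of each block outside $\mathcal I\times\mathcal I$ by zero. Write $\|\cdot\|_*$ for the largest absolute row or column sum of a matrix, which is a submultiplicative norm. Then $\|\cB\|_*\le C\alpha_n$ and $\|\cG_{\mathcal I}\|_*\le CL_n$. Therefore
\[
\cT=\cB(1-\cG_{\mathcal I}\cB)^{-1}
\]
is well defined, its blocks are supported on $\mathcal I\times\mathcal I$, and $\|\cT\|_*\le C\alpha_n$. If $k$ belongs to the pair $\nu\in J$, the entries in the $k$th row of any block of $\cT$ are $O(|h_\nu|)$.

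Write $\cG=\cM+\mathring\cG$, where $\cM$ has the blocks $\langle G\rangle I$. The resolvent of $\cA(g+th)$ at $z$ exists and equals
\[
\cG+\cG\cT\cG=\cM+\cM\cT\cM+\big(\mathring\cG+\mathring\cG\cT\cM+\cM\cT\mathring\cG+\mathring\cG\cT\mathring\cG\big).
\]
Each of $\cT$, $\cT\cM$, $\cM\cT$ and $\cM\cT\cM$ has $\|\cdot\|_*\le1$, and $\sum_{k\in\mathcal I}|v_k|\le1$ for $v\in\cV$. So any block $B$ of the expression in parentheses satisfies
\[
|B_{uv}|\le C\Upsilon+C|\mathcal I|\Upsilon^2\le C\Upsilon\qquad(u,v\in\cV),
\]
and $\|B\|_\cV\le CK^{1/4}$ by (\ref{norms}).

Now let $B$ be a block of $\cM\cT\cM$. Then $|\langle B\rangle|\le|\mathcal I|/n$. For $v\in\cV$, the vectors $Bv$ and $B^Tv$ have $\ell^1$ norm at most one, so $\sum_{u\in\cV}(|B_{uv}|^4+|B_{vu}|^4)\le C$. Also $\sum_k|B_{kk}|^4\le CL_n^8\sum_\nu|h_\nu|^4$. Thus $\|B\|_\cV\le C(\log n)^3$. The blocks of $\cM$ have norm at most $L_n$, and (\ref{Qsmall}) gives $Q(g+th)\le1$.

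In particular, no eigenvalue meets $\Gamma$ along this path, so $N(g+h)=N(g)$. By (\ref{Sderivative}), $|S(g+h)-S(g)|\lesssim n^{5\gamma-1/6}$, which tends to zero if $\epsilon$ is small. Hence $\Phi(g+h)=f(N(g),S(g))+o(1)$ on the event considered. Elsewhere $\Phi\ge0$.
\end{proof}

\subsection{Proof of Proposition \ref{comparison}}\label{secinterpolation}
\begin{proof}
Condition on the vector $h$ of (\ref{defh}), and assume that it is sparse, with support $J$. Until the last step, all expectations are conditional on $h$. The $w_\nu$ are still independent. They equal $h_\nu$ on $J$, and off $J$ they have their original law conditioned on $|w_\nu|\le n^{-\gamma}$. Write
\[
w=h+m+\tilde w,
\]
where $m$ is deterministic, $\tilde w$ is centered, and both vanish on $J$. Using (W1) and integrating (\ref{weak}), we obtain for $i<j$
\begin{equation}\label{moments}
\begin{gathered}
|m_{ij}|\le Cn^{-2+3\gamma},\qquad
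\big|\operatorname{Cov}(\tilde w_{ij})-\operatorname{Cov}(g_{ij})\big|\le Cn^{-2+2\gamma}+Cn^{-1}1_{\{(i,j)\in J\}},\\
\E|\tilde w_{ij}|^3\le Cn^{-3/2},\qquad\E|\tilde w_{ij}|^4\le Cn^{-2}\log n,\qquad\E|\tilde w_{ij}|^5\le Cn^{-2-\gamma},
\end{gathered}
\end{equation}
and on the diagonal
\begin{equation}\label{diagmoments}
|m_{ii}|\le Cn^{-1+\gamma},\qquad\E|\tilde w_{ii}|^2\le Cn^{-1}\log n,\qquad\E|\tilde w_{ii}|^3\le Cn^{-1-\gamma}.
\end{equation}
For each of the $64$ ordered triples of coordinates, the corresponding third cumulants of the $\tilde w_{ij}$, $i<j$, can be written $Cn^{-3/2}\kappa_{ij}$, where $\kappa$ is strictly upper triangular with entries in $[-1,1]$. Let $\cV$ consist of the standard basis and the rows and columns of these $64$ matrices $n^{-1/2}\kappa$. This family is admissible, and we use it to define $\Phi$.

Take $g$ independent of $w$, and put $w(t)=h+tm+\sqrt t\,\tilde w+\sqrt{1-t}\,g$. For $0<t<1$, Gaussian integration by parts gives
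\[
\frac{\ud}{\ud t}\E\Phi(w(t))=\sum_\nu\E\Big[m_\nu\cdot\nabla_\nu\Phi+\frac{\tilde w_\nu\cdot\nabla_\nu\Phi}{2\sqrt t}-\frac12\Tr\big(\operatorname{Cov}(g_\nu)\nabla_\nu^2\Phi\big)\Big],
\]
with all derivatives evaluated at $w(t)$. Expand the middle term in $\tilde w_\nu$ by Lemma \ref{cumulant}, with $q=4$ off the diagonal and $q=2$ on it. Every differentiation produces a factor $\sqrt t$, which cancels the singularity at $t=0$. Apart from the remainders, all derivatives of $\Phi$ are still evaluated at the common point $w(t)$, so we can sum over $\nu$ inside the expectation.

By Lemma \ref{derivatives}, (\ref{moments}) and (\ref{diagmoments}), the contributions are as follows, uniformly in $t$ and $h$. (Note that $\log n\lesssim1$.)
\begin{itemize}
\item The first derivatives give $\lesssim n^{3\gamma-1/6}$, by (b).
\item The second derivatives give $\lesssim n^{2\gamma-1/6}+|J|/n$, by (a) and (b). Off the diagonal, only the difference of the two covariances appears.
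\item The third derivatives give $\lesssim n^{-1/12}$, by (c).
\item The fourth derivatives give $\lesssim n^{-1/6}$, by (b).
\item The remainders give $\lesssim n^{-\gamma}$, by (a).
\end{itemize}
Consequently,
\[
|\E\Phi(w)-\E\Phi(g+h)|\le CK^{C_0}n^{-\gamma}.
\]
Since $C_0$ is absolute, we can fix $\epsilon$ so small that this tends to zero and that Lemma \ref{sparse} applies. As $f(N,S)\ge\Phi$, we obtain
\[
\E\big[f(N(w),S(w))\,\big|\,h\big]\ge\E\big[f(N(g),S(g))1_{\Omega_\delta}\big]-o(1),
\]
uniformly over sparse $h$. Averaging over $h$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}, parts (i) and (ii)}\label{secconclusion}
Applying Proposition \ref{comparison} to both $f$ and $1-f$, we see that
\begin{equation}\label{twosided}
\E f(N(w),S(w))-\E f(N(g),S(g))\to0,
\end{equation}
provided the rectangles satisfy
\begin{equation}\label{avoid}
\lim_{\delta\to0}\limsup_{n\to\infty}\PP[\Omega_\delta^c]=0.
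\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{The point process when $0<\sigma\le\infty$.} Fix finitely many bounded rectangles in $\R^2$ with sides parallel to the axes, and let $R_l$ be their images under $(\xi,\eta)\mapsto c_n+a_n\xi+\ii b_n\eta$. Since $b_n\ge ca_n$, the $\delta a_n$-neighbourhood of $\Gamma$ corresponds to a subset of the $C\delta$-neighbourhood of a fixed finite union of segments. Almost surely $Z_\sigma$ has no point on these segments, so Theorem \ref{bender} gives (\ref{avoid}). By (\ref{twosided}) and Theorem \ref{bender}, the numbers of points of $Z_n^w$ in the given rectangles converge jointly in distribution to those of $Z_\sigma$. Since the rectangles were arbitrary, $Z_n^w$ converges weakly to $Z_\sigma$.

\emph{The point process when $\sigma=0$.} Let $\varphi$ be continuous with compact support in $(-M,M)^2$. Divide $[-M,M)$ into $k_0$ half-open intervals $I_l$ of equal length, with midpoints $t_l$, and put
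\[
R_l=\{c_n+a_n(\xi+\ii\eta):\ \xi\in I_l,\ |\eta|\le1\}.
\]
For the Gaussian ensemble, the eigenvalues with $\xi_j\ge-M-1$ have $s_j\le Cn^{-2/3}$. So (\ref{ysum}) gives
\[
\E\sum_{j:\,\xi_j\ge-M-1}\eta_j^2\le C.
\]
Thus the second coordinates of these points are bounded in probability. In particular, the imaginary parts of the corresponding eigenvalues are $O_\PP(\sigma_na_n)$, with $\sigma_n\to0$. Together with Theorem \ref{bender}, this gives (\ref{avoid}). It also shows that $(N(g),S(g))$ converges in distribution to $(N^0,S^0)$, where $N_l^0$ is the number of points of $Z_0$ in $I_l\times\R$ and $S_l^0$ is the sum of their second coordinates. By (\ref{twosided}), $(N(w),S(w))$ has the same limit.

For large $n$, every eigenvalue of $A(w)$ with $\varphi(\xi_j,\eta_j)\ne0$ lies in some $R_l$. If $N_l\le1$ for all $l$, then
\[
\Big|\sum_j\varphi(\xi_j,\eta_j)-\sum_lN_l\,\varphi(t_l,S_l)\Big|\le\omega_\varphi(M/k_0)\sum_lN_l,
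\]
where $\omega_\varphi$ is the modulus of continuity of $\varphi$. The same inequality holds for $Z_0$. The sum $\sum_lN_l^0$ does not depend on $k_0$, and $\PP[\max_lN_l^0\ge2]\to0$ as $k_0\to\infty$ because the Airy point process is simple. Letting $n\to\infty$ and then $k_0\to\infty$, we find that the sum of $\varphi$ over $Z_n^w$ converges in distribution to its sum over $Z_0$. Hence $Z_n^w$ converges weakly to $Z_0$.

\emph{The last particle.} Let $\sigma\in[0,\infty]$ and $t\in\R$. The weak convergence just proved gives, for every $M>|t|$,
\[
\limsup_{n\to\infty}F_n^w(t)\le\PP\big[Z_\sigma\text{ has no point in }(t,M)\times(-M,M)\big].
\]
Letting $M\to\infty$ yields $\limsup F_n^w(t)\le F_\sigma(t)$.

For the opposite bound, apply Proposition \ref{comparison} with $\xi_*=t$, $f=1_{\{N_1=0\}}$ and the single rectangle
\[
R_1=\{z:\ c_n+a_nt\le\re z\le n,\ |\im z|\le n\}.
\]
We have $\|A(w)\|\le2n\max_\nu|w_\nu|$. So by (\ref{maxentry}) and its analogue for $g$, both $A(w)$ and $A(g)$ have norm at most $n/2$ with probability $1-o(1)$. In that case $N_1(w)=0$ implies that $\max_j\xi_j\le t$ for $A(w)$, while $\max_j\xi_j\le t-\delta$ for $A(g)$ implies both $N_1(g)=0$ and $\Omega_\delta$. Therefore
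\[
\liminf_{n\to\infty}F_n^w(t)\ge\lim_{n\to\infty}F_n^g(t-\delta)=F_\sigma(t-\delta).
\]
Since $F_\sigma$ is continuous, letting $\delta\to0$ completes the proof.
\end{proof}

\appendix
\section{}
We collect here three standard facts used above.

\begin{lemma}\label{hadamard}
Let $\{\lambda_j\}$ be a finite determinantal process with a positive semidefinite kernel and intensity $\rho$, and let $\psi\ge0$. Then
\[
\E\prod_j(1+\psi(\lambda_j))\le\exp\int\psi\rho,\qquad
\E\Big(\sum_j\psi(\lambda_j)\Big)^q\le\sum_{\mathcal P}\prod_{B\in\mathcal P}\int\psi^{|B|}\rho,
\]
where $\mathcal P$ runs over the partitions of $\{1,\dots,q\}$.
\end{lemma}

\begin{proof}
Expand the left hand sides in terms of the correlation functions $\rho_k$, and use Hadamard's inequality $\rho_k(z_1,\dots,z_k)\le\rho(z_1)\cdots\rho(z_k)$.
\end{proof}

\begin{lemma}\label{haar}
Let $B$ be a deterministic $n\times n$ matrix with trace zero, let $U$ be Haar unitary, and let $|u|,|v|\le1$. Then, for every integer $q\ge1$,
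\[
\E|u^*UBU^*v|^{2q}\le C_q\big(\|B\|_\HS/n\big)^{2q}.
\]
\end{lemma}

\begin{proof}
By polarization it suffices to bound the moments of $x^*Bx$ for $x$ uniform on the unit sphere, and we may assume that $B$ is Hermitian. Write $x=\zeta/|\zeta|$, where $\zeta$ is a standard complex Gaussian vector. Since $|\zeta|$ is independent of $x$ and $\E|\zeta|^{4q}\ge n^{2q}$,
\[
n^{2q}\,\E|x^*Bx|^{2q}\le\E|\zeta^*B\zeta|^{2q}.
\]
If $\mu_k$ are the eigenvalues of $B$, then $\zeta^*B\zeta$ is distributed as $\sum_k\mu_k(|\zeta_k|^2-1)$. By Rosenthal's inequality, its moment of order $2q$ is at most $C_q\|B\|_\HS^{2q}$.
\end{proof}

\begin{lemma}\label{cumulant}
Let $y=(y^\mu)$ be a bounded centered random vector of dimension at most four, and let $\phi$ be smooth with bounded derivatives of order $q\geq 2$. Then
\begin{multline*}
\E\,y^\mu\phi(y)=\sum_{k=1}^{q-1}\frac1{k!}\sum_{\mu_1,\dots,\mu_k}\operatorname{cum}(y^\mu,y^{\mu_1},\dots,y^{\mu_k})\,\E\,\partial_{\mu_1}\cdots\partial_{\mu_k}\phi(y)\\
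+O\big(\E|y|^{q+1}\sup|\nabla^q\phi|\big),
\end{multline*}
where $\operatorname{cum}$ denotes the joint cumulant and the constant depends only on $q$.
\end{lemma}

\begin{proof}
Let $M(t)=\E e^{t\cdot y}$. Comparing Taylor coefficients in $\partial_\mu M=M\,\partial_\mu\log M$ shows that the formula is exact for polynomials of degree less than $q$. We may therefore subtract from $\phi$ its Taylor polynomial of degree $q-1$ at the origin, after which $|\nabla^k\phi(y)|\le C|y|^{q-k}\sup|\nabla^q\phi|$. A cumulant of order $k+1$ is at most $C\E|y|^{k+1}$ in modulus. By H\"older's inequality, every term on both sides is then bounded by the stated remainder.
\end{proof}

\end{document}
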